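\documentclass{article}

\usepackage{amsmath,amssymb}

\newcommand{\proof}{{\bf Proof:  }}
\newcommand{\remark}{{\bf Remark:  }}
\newcommand{\example}{{\bf Example:  }}
\newcommand{\hb}{\hspace*{\fill}$\Box$}
\newcommand{\st}{\operatorname{st}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Wy}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\parindent0pt
\parskip1ex

\title{\bf Counting rational points of linear quotients and Hamiltonian reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract} Reineke's polynomiality theorem for moduli of stable quiver representations is extended to all representations of all reductive groups, with a closed formula, and further to all Luna strata of their Hamiltonian reductions. The Hall algebra is replaced by integration over the building of the group, and the moment map relations are accounted for by a sum over $\mathfrak{sl}_2$-triples.
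\end{abstract}

\section{Introduction}\label{introduction}

A moduli space of stable quiver representations is the quotient of an open subset of a vector space by a product of general linear groups. Reineke \cite[Theorem 6.2]{R} proved that its number of points over a field with $q$ elements is an integral polynomial in $q$, even when there are semistable representations which are not stable. Mozgovoy and Reineke \cite{MR} turned his recursion into an explicit formula. Both arguments take place in a Hall algebra, and so they need an abelian category. They also use that this category is hereditary, which excludes relations.

This paper removes the first restriction, and removes the second one for relations of moment map type. For every split reductive group, every representation and every stability, the stable and the semistable quotient are counted over all finite fields by polynomials (Theorem \ref{linear}). These are given by a closed formula in the roots and weights (Theorem \ref{closed}).

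The main result (Theorem \ref{main}) allows in addition the moment map equations of any connected normal subgroup, for any symplectic representation. It states that the stable quotient, the singular semistable quotient, and each of its Luna strata have polynomial count. Nothing is assumed about genericity of the parameters, flatness of the moment map or the stabilizers. Besides quiver moduli, this covers quiver varieties at arbitrary parameters, their orthogonal and symplectic analogues, and reductions by exceptional groups. In the presence of relations, finitely many primes have to be excluded and the ground ring may have to be enlarged; section \ref{examples} shows that both are needed.

When all semistable points are stable, the points of smooth projective quotients were counted by Kirwan \cite{Kir}, and those of quiver varieties by Crawley-Boevey and Van den Bergh \cite{CBVdB} and Hausel \cite{Ha}, whose Fourier transform we use. Bozec, Schiffmann and Vasserot \cite{BSV} counted the nilpotent representations of preprojective algebras; Proposition \ref{nullcone} is a version of their formula for an arbitrary group, with a different proof. For general groups and self-dual representations, \cite{BDIKP} describes intersection cohomology and BPS cohomology, which differ from the point count on a singular quotient.

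Reineke's Hall algebra identity becomes the computation of the Euler characteristic of a convex cone in the building (section \ref{identity}). Together with a Moebius inversion over tori, this settles the case without relations (section \ref{arithmetics}). The relations are treated in section \ref{key}, where we deform the cone without changing a certain exponential sum, until the sum can be evaluated by $\mathfrak{sl}_2$-theory. Polynomiality is deduced in section \ref{counting}.

\section{Linear quotients and Hamiltonian reductions}\label{quotients}

We work over a perfect field $k$. Varieties and stabilizers carry their reduced structure, $H^0$ is the identity component of a group $H$, and characters are written additively.

\begin{definition} A datum $\D=(G,K,W,V,\theta,\zeta)$ consists of a connected reductive group $G$, a connected normal subgroup $K$, a representation $W$ of $G$ with an invariant symplectic form $\omega$, a representation $V$ of $G/K$, a character $\theta$ of $G$, and a $G$-invariant linear form $\zeta$ on $\fk={\rm Lie}\,K$. If $W\neq0$, we require ${\rm char}\,k\neq2$. We put $E=W\oplus V$ and $X=\mu^{-1}(0)$, where
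$$\mu:E\rightarrow\fk^*,\qquad\mu(u,v)(\xi)=\tfrac12\omega(\xi u,u)-\zeta(\xi).$$
The datum is called linear if $K=1$ and $W=0$, so that $X=V$.
\end{definition}

Stability is understood as in \cite{Ki}, and is tested over $\overline{k}$. For a point $x$ of a representation $E$, put $\hat x=(x,1)\in E\oplus k_{-\theta}$. Then $x$ is semistable if some semi-invariant of weight $a\theta$ with $a>0$ does not vanish at $x$, and unstable otherwise. It is polystable if $G\hat x$ is closed. In this case $G_x^0$ is reductive and contained in $\ker\theta$, and $x$ is stable if $G_x^0=1$. Each fibre of the quotient map $\pi:E^{ss}\rightarrow E^{ss}/\!/G$ contains exactly one polystable orbit, which lies in the closure of all its other orbits. A vector is called null if all homogeneous invariants of positive degree vanish on it, or equivalently, if it has only positive weights for some cocharacter.

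The moduli spaces of $\D$ are $M^{ss}=\pi(X^{ss})$ and $M^s=\pi(X^s)$. In characteristic zero, the stabilizers $H$ of polystable points fall into finitely many conjugacy classes, which divide $M^{ss}$ into the Luna strata $M_{(H)}$ \cite{L1}. Quiver moduli arise from the linear data with $G=PG_d$ and $V=R_d$, in the notation of \cite{R}. Hamiltonian reductions arise from $K=G$ and $V=0$.

Let $A\subset G$ be a linearly reductive subgroup. Then
$$\D^A=(Z_G(A)^0,Z_K(A)^0,W^A,V^A,\theta,\zeta)$$
is again a datum. Its zero fibre is $X^A$, since an $A$-invariant linear form on $\fk$ is determined by its restriction to $\fk^A$. We will use the criterion of Luna \cite{L2} and Richardson \cite{Ri}: a point of $E^A$ is polystable for $G$ if and only if it is polystable for $Z_G(A)^0$.

\section{An identity on the building}\label{identity}

From now on $k$ has $q$ elements. We write $|Z|$ for the number of $k$-points of $Z$. Sums over points, subgroups and similar objects run over those defined over $k$.

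Let $G$ be connected reductive with $N$ positive roots. Put $\epsilon_G=(-1)^{{\rm rank}_kG}$ and $\st(G)=\epsilon_Gq^N$. The maximal tori $T$ of $G$ satisfy
\begin{equation}\label{tori}\sum_T1=q^{2N},\qquad\sum_T\epsilon_T=\st(G),\qquad\sum_T|T|=|G|.\end{equation}
If $\Lambda$ is the cocharacter lattice and $\Wy$ the Weyl group, the possible Galois actions on $\Lambda$ form a coset $\Wy w_0$, with $w_0=1$ for split $G$. The torus $T_w$ belonging to $w\in\Wy w_0$ has order $\det(q-w)$, and for a conjugation invariant function $F$ we have
\begin{equation}\label{average}\frac1{|G|}\sum_T|T|\,F(T)=\frac1{|\Wy|}\sum_{w\in\Wy w_0}F(T_w).\end{equation}
For these facts see \cite[3.3, 3.4]{Ca}.

Let $Y(T)$ be the real vector space spanned by the $k$-cocharacters of $T$, and let $Y(G)$ be the union of the finitely many $Y(T)$. An element $\lambda\in Y(G)$ grades every representation $E=\bigoplus_{j\in{\bf R}}E_j$. We use the notation $E_{\geq a}$, $E_{>a}$ and $x=\sum_jx_j$, leaving $\lambda$ implicit. The vectorial building $\B(G)$ is obtained by identifying $\lambda$ with its $|\fg_{>0}|$ conjugates under $U_\lambda(k)$, where $U_\lambda$ is the unipotent radical of the parabolic subgroup defined by $\lambda$. The filtration $E_{\geq a}$ only depends on the class of $\lambda$. The building is a finite complex of polyhedral cones. Any two points lie in a common apartment $Y(T)$, and the segment joining them depends continuously on its end points. In particular, $\B(H)$ embeds into $\B(G)$ for a connected reductive subgroup $H$.

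All integrals are taken with respect to the Euler characteristic $\chi_c$, which gives the mass $(-1)^d$ to a relatively open convex polyhedron of dimension $d$. The integrands will be constant on the pieces of a finite polyhedral decomposition. We have
\begin{equation}\label{abelian}\int_{\B(G)}F=\int_{Y(G)}\frac{F}{|\fg_{>0}|}=\frac1{\st(G)}\sum_T\epsilon_T\int_{Y(T)}F.\end{equation}
Indeed, $\lambda\in Y(T)$ means that $T\subset Z_G(\lambda)$, and by (\ref{tori}) the signs of these tori add up to $\st(Z_G(\lambda))=\st(G)/|\fg_{>0}|$. For $F=1$, formulas (\ref{tori}) and (\ref{abelian}) give $\chi_c(\B(G))=\st(G)$.

For a $k$-point $x$ of any representation $E$, and a character $\theta$, define
$$C_x=\{\lambda\in\B(G):x\in E_{\geq0},\ \langle\theta,\lambda\rangle\leq0\},\qquad\st(x)=\chi_c(C_x).$$
Thus $C_x$ consists of the directions in which $\hat x$ has a limit.

\begin{lemma}\label{steinberg} If $x$ is polystable, then $C_x=\B(G_x^0)$ and $\st(x)=\st(G_x^0)$. Otherwise $\st(x)=0$.
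\end{lemma}

\proof Suppose that $G\hat x$ is closed, and let $\lambda\in C_x$. By \cite[Theorems 3.1, 3.3]{BMRT}, a limit of $\hat x$ along $\lambda$ which lies in $G\hat x$ has the form $g\hat x$ with $g\in U_\lambda(k)$. This applies to real $\lambda$ too, since only the signs of finitely many weights matter. Then $g^{-1}\lambda g$ fixes $\hat x$, which proves the first claim.

Suppose that $G\hat x$ is not closed. By \cite[Theorem 4.2]{Ke}, there is $\lambda_0\in C_x$ along which the limit lies outside $G\hat x$. The cone $C_x$ meets each apartment in a closed convex cone, so it contains the segment from $\lambda_0$ to any $\lambda\in C_x\setminus0$. This segment avoids $0$. Otherwise a representative of $\lambda_0$ and its negative would both lie in $C_x$, and this representative would fix $\hat x$; but the limits along different representatives are conjugate. Hence $C_x\setminus0$ is contractible. It is the product of ${\bf R}_{>0}$ and a compact polyhedron, so $\chi_c(C_x)=1-1=0$.\hb

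\remark For the automorphism group of a polystable quiver representation $M$, the number $\st({\rm Aut}(M))$ is the coefficient $\gamma_M$ of \cite[Lemma 3.4]{R}. The convexity argument is that of \cite{Se}, and $C_x$ is a degeneration fan in the sense of \cite{HL}.

\section{Arithmetics of stable points}\label{arithmetics}

For a datum $\D$ over $k$, we put
$$\Sigma(\D)=\sum_{x\in X}\st(x).$$
A torus $S\subset\ker\theta$ is called a flat if it is trivial, or if it is the largest central torus of $Z_G(S)$ acting trivially on $E^S$. Inside a maximal torus, the latter means that $S$ is the identity component of the common kernel of some roots and some weights of $E$. So the flats defined over $k$ form a finite poset; let $m$ be its Moebius function. Inversions over such posets are used for stacks in \cite{Jo,BHIK}.

Let $a(S)$ be the number of polystable $x\in X$ such that $S$ is a maximal torus of $G_x^0$. By the criterion of section \ref{quotients}, these are the points of $X^S$ which are stable for $Z_G(S)/S$. Thus $a(S)=0$ unless $S$ is a flat, and $a(1)=|X^s|$.

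\begin{proposition}\label{moebius} For every flat $S$, we have
$$\epsilon_S\,a(S)=\sum_{S'\supset S}m(S,S')\,\Sigma(\D^{S'}).$$
Moreover, $|M^s|=a(1)/|G|$ and $|M^{ss}|=\sum_S|S|\,a(S)/|G|$.
\end{proposition}

\proof For polystable $x\in X^S$, the maximal tori of the stabilizer in $Z_G(S)$ are the maximal tori of $G_x^0$ containing $S$. Lemma \ref{steinberg} and (\ref{tori}) therefore give $\Sigma(\D^S)=\sum_{S'\supset S}\epsilon_{S'}a(S')$, which we invert. Next, Lang's theorem gives
\begin{equation}\label{orbit}\sum_{x\in O}|G_x^0|=|G|\end{equation}
for every orbit $O$ defined over $k$. We sum this over the stable, respectively polystable, orbits, and expand $|G_x^0|$ by the last formula in (\ref{tori}).\hb

Now let $\D$ be linear. For $w\in\Wy w_0$, let $\mathcal{L}^w$ be the poset of $w$-stable flats in a fixed maximal torus, and let $m_w$ be its Moebius function. For $S\in\mathcal{L}^w$, let $N(S)$ be the number of positive roots vanishing on $S$, and let ${\rm sgn}_S(w)$ be the sign by which $w$ acts on their product. The kernels of $\theta$ and of the weights of $V$ cut the fixed space $\Lambda_{\bf R}^w$ into relatively open cones $\tau$. Let $v(S,\tau)$ be the number of weights of $V$, with multiplicities, which vanish on $S$ and are non-negative on $\tau$.

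\begin{theorem}\label{closed} For every linear datum over any finite field, we have
$$|M^s|=\frac1{|\Wy|}\sum_{w\in\Wy w_0}\ \sum_{S\in\mathcal{L}^w}\frac{m_w(1,S)\,{\rm sgn}_S(w)}{\det(q-w)}\sum_{\tau:\,\theta|_\tau\leq0}(-1)^{\dim\tau}q^{v(S,\tau)-N(S)}.$$
\end{theorem}

\proof Put $L=Z_G(S)$. Exchanging sum and integral and applying (\ref{abelian}), we find
$$\Sigma(\D^S)=\int_{\B(L),\,\theta\leq0}|V^S_{\geq0}|=\sum_{T\supset S}\epsilon_T\epsilon_L\,q^{-N(S)}\int_{Y(T),\,\theta\leq0}|V^S_{\geq0}|.$$
For $T=T_w$, write $w=w'w''$, where $w'$ lies in the Weyl group of $L$ and $w''$ preserves the positive roots of $L$. Then $\epsilon_T=\det(-w)$ and $\epsilon_L=\det(-w'')$, so $\epsilon_T\epsilon_L=\det w'={\rm sgn}_S(w)$. The claim follows from Proposition \ref{moebius} and (\ref{average}).\hb

\section{The key calculation}\label{key}

In the presence of relations, the same procedure would require the numbers $|X\cap E_{\geq0}|$, for which we have no formula. We will instead express $\Sigma(\D)$ through the numbers $|X^\lambda|=|X\cap E_0|$.

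By a triple we mean an $\mathfrak{sl}_2$-triple $\phi=(e,h,\xi)$ in $\fk$, possibly zero, with $[h,\xi]=-2\xi$. We need some standard facts which can fail in small characteristic.

\begin{definition}\label{tame} A datum is called tame if the following holds over $\overline k$, for all polystable $x\in X$ and $H=G_x$.
\begin{enumerate}
\item The annihilators $\fg_x$ and $\fk_x$ of $x$ are the Lie algebras of $H$ and $K_x$. The $H$-modules $E$ and $\fg$ are semisimple.
\item Let $N$ be an $H$-stable complement to $\fg x$ in $E$, and $N^{\rm null}$ its set of null vectors for $H$. Then $(g,n)\mapsto g(x+n)$ is a bijection from $G\times^HN^{\rm null}$ to $\pi^{-1}\pi(x)$. If $(x+n,1)$ has a limit along a cocharacter, for $n\in N^{\rm null}$, then so does $\hat x$.
\item If $z\in E$ is unstable and is annihilated by $\xi\in\fk$, then $(z,\xi)\in E\oplus\fk$ is unstable. If $n\in E$ is null for $H$ and is annihilated by $\xi\in\fk_x$, then $n\in E_{>0}$ and $\xi\in\fk_{\geq0}$ for some cocharacter of $H$.
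\item Each triple $\phi$ is the differential of a unique homomorphism ${\rm SL}_2\rightarrow K$ under which $E$ and $\fg$ are sums of symmetric powers ${\rm Sym}^m$ of the standard representation, with $m<p$ in characteristic $p$. Its scheme-theoretic centralizers in $G$, in $K$, and in $H$ if $\phi$ lies in $\fk_x$, are smooth and reductive. A point of $X^\phi$ is polystable for $G$ if and only if it is so for $Z_G(\phi)^0$.
\item For nilpotent $\xi\in\fk_x$, the triples $(e,h,\xi)$ in $\fk_x$ correspond bijectively to the points of the non-empty affine space $\{h\in[\xi,\fk_x]:[h,\xi]=-2\xi\}$.
\end{enumerate}
\end{definition}

In characteristic zero, every datum is tame. The map in (2) is an isomorphism by the slice theorem \cite{L1}, and the statement on limits follows by projecting to $G/H$. Property (3) holds since the stabilizer of an unstable or null vector lies in its optimal parabolic subgroup \cite{Ke}. Properties (4) and (5) are the theorems of Jacobson--Morozov and Kostant \cite{Ko}, together with Luna's criterion.

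A complex datum has only finitely many classes of stabilizers $H$ and of triples, and a cocharacter matters above only through the signs of finitely many weights. So these properties are constructible conditions on a model of the datum. Over a sufficiently large finitely generated ring $R\subset{\bf C}$, all geometric fibres of the model are therefore tame.

For the rest of the section, $\D$ is a tame datum over $k$. By (4), each triple defines a datum $\D^\phi$ with zero fibre $X^\phi$. Fix a non-trivial additive character $\psi$ of $k$. For $\xi\in\fk$, let $r(\xi)$ be the rank of $\xi$ on $W$, and define $\gamma(\xi)$ by
\begin{equation}\label{gauss}\sum_{u\in W}\psi(\tfrac12\omega(\xi u,u))=\gamma(\xi)\,|W|\,q^{-r(\xi)/2}.\end{equation}
This Weil index only depends on the Witt class of the non-degenerate part of the quadratic form. In even rank it is $1$ for a hyperbolic form and $-1$ otherwise. In odd rank it changes sign when the form is multiplied by a non-square. For $\phi=(e,h,\xi)$, with $\fk^\xi$ the centralizer of $\xi$, we put
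$$c(\phi)=\gamma(\xi)\,q^{r(\xi)/2+\dim\fk^\xi}.$$
We write $[P]$ for the indicator of a statement $P$. Using the function $\st$ of the representation $E\oplus\fk$, define for $z\in E$
\begin{equation}\label{J}J(z)=\sum_{\xi\in\fk}\st(z,\xi)\,\psi(\mu(z)(\xi))=\int_{C_z}|\fk_{\geq0}|\cdot[\mu(z_0)=0].\end{equation}
The two expressions agree since $\mu(z)(\xi)=\mu(z_0)(\xi_0)$ on $E_{\geq0}\oplus\fk_{\geq0}$. We will sum $J$ separately over the unstable points and over each fibre of $\pi$. Both cases rest on the next lemma.

Let $Y=Y'\oplus Y''\oplus\fk$ be a representation of $G$, taken with the trivial character. We say that a polynomial has bidegree $(a,b)$ if it is homogeneous of degree $a$ on $Y''$ and of degree $b$ on $\fk$. Define the slope $s(y)$ of $y\in Y$ as the minimum of $b/a$ over the invariants of bidegree $(a,b)$ with $a>0$ which do not vanish at $y$. The minimum exists by finite generation; if there is no such invariant, put $s(y)=\infty$. For $\lambda\in\B(G)$ and rational $\varepsilon>0$, put
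$$Y(\lambda,\varepsilon)=Y'_{\geq0}\oplus Y''_{\geq\varepsilon}\oplus\fk_{\geq-1}.$$

\begin{lemma}\label{slopes}
\begin{enumerate}
\item For all $y\in Y$, we have $\int_{\B(G)}[y\in Y(\lambda,\varepsilon)]=\st(y)\cdot[s(y)\geq\varepsilon]$.
\item Let $f$ be an invariant of bidegree $(d,1)$ all of whose critical points have slope $0$ or $\infty$. If $d\varepsilon<1$, then $\sum_{s(y)=\varepsilon}\st(y)\,\psi(f(y))=0$.
\end{enumerate}
\end{lemma}

\proof Shift the $\lambda$-weights by $-\varepsilon$ on $Y''$ and by $1$ on $\fk$, and let $y_{(j)}$ be the component of $y$ of shifted weight $j$. Then $Y(\lambda,\varepsilon)$ is the non-negative part of $Y$, and an invariant of bidegree $(a,b)$ has shifted weight $b-\varepsilon a$. On $Y(\lambda,\varepsilon)$ it vanishes if $b<\varepsilon a$, and it only depends on $y_{(0)}$ if $b=\varepsilon a$. Hence every $y\in Y(\lambda,\varepsilon)$ has $s(y)\geq\varepsilon$, with equality if and only if $s(y_{(0)})=\varepsilon$. This proves the first part for $s(y)<\varepsilon$.

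Let $s(y)\geq\varepsilon$, and let $l$ be a denominator of $\varepsilon$. Let ${\bf G}_m$ act on $Y',Y'',\fk$ with weights $0,-l\varepsilon,l$. All $G$-invariants of negative weight vanish at $y$, so $y$ is unstable for $G\times{\bf G}_m$ and the character $(g,t)\mapsto t^{-1}$. Its cone in $\B(G)\times{\bf R}$ is the disjoint union of $C_y\times0$ and a copy of $\{\lambda:y\in Y(\lambda,\varepsilon)\}\times{\bf R}_{>0}$. By Lemma \ref{steinberg} this cone has Euler characteristic zero, which proves the first part.

Consequently, the sum in the second part is the integral over $\lambda$ of
$$\sum_{y\in Y(\lambda,\varepsilon),\ s(y_{(0)})=\varepsilon}\psi(f(y)).$$
The polynomial $f$ has shifted weight $\rho=1-d\varepsilon>0$. On $Y(\lambda,\varepsilon)$ it therefore equals $df_{y_{(0)}}(y_{(\rho)})$ plus terms not involving $y_{(\rho)}$. The form $df_{y_{(0)}}$ vanishes in all shifted weights other than $\rho$, and it is non-zero because $0<s(y_{(0)})<\infty$. So the summation over $y_{(\rho)}$ gives zero.\hb

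\begin{lemma}\label{unstable} The sum of $J(z)$ over the unstable $z\in E$ is zero.
\end{lemma}

\proof Take $Y'=E$, $Y''=k_{-\theta}$ and $f(z,t,\xi)=\mu(z)(\xi)$, so that $d=0$. Points with $t=0$ have slope $\infty$. For $t\neq0$, the slope is positive if and only if $z$ is unstable, and infinite if and only if $(z,\xi)$ is unstable; moreover $\st(z,t,\xi)=\st(z,\xi)$. At a critical point we have $\xi z=0$, so its slope is $0$ or $\infty$ by \ref{tame}(3). Since $\st(z,\xi)=0$ for unstable $(z,\xi)$, the sum in question is $\frac1{q-1}\sum_{0<s(y)<\infty}\st(y)\psi(f(y))$. This vanishes by Lemma \ref{slopes}.\hb

Now let $x\in X$ be a polystable $k$-point with stabilizer $H$. We construct the usual symplectic slice, as is done for quivers in \cite{CB}. All subspaces below are $H$-stable and defined over $k$; they exist by \ref{tame}(1).

Write $\fk=\fk_x\oplus\fm$. The subspace $\fk x\simeq\fm$ of $W$ is isotropic, since $\mu(x)=0$ and $\zeta$ vanishes on commutators. Choose an isotropic subspace $\fm^*\subset W$ in duality with it. We get an orthogonal decomposition
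\begin{equation}\label{decomposition}W=(\fk x\oplus\fm^*)\perp W'\perp W'',\end{equation}
where $K_x^0$ acts trivially on $W''$ and has no invariants in $W'$. The space $\fg x$ lies in $\ker d\mu_x=\fk x\oplus W'\oplus W''\oplus V$, and $K_x^0$ acts trivially on $\fg x/\fk x$. Thus $\fg x$ is the sum of $\fk x$ and a subspace of $W''\oplus V$. Let $V'$ be a complement to the latter in $W''\oplus V$. Then
$$\D'=(H^0,K_x^0,W',V',0,0)$$
is a datum, whose associated objects we mark with a prime, and $N=\fm^*\oplus E'$ is a complement to $\fg x$ in $E$.

\begin{lemma}\label{slice} We have $\sum_{n\in N^{\rm null}}J(x+n)=|\fm|\sum_{n'\in (E')^{\rm null}}J'(n')$.
\end{lemma}

\proof Write $n=\eta+n'$ with $\eta\in\fm^*$ and $n'\in E'$. Restricting to $\fk_x$ and to $\fm$ splits the equation $\mu(x+n)=0$ into
$$\mu'(n')=0\quad\mbox{and}\quad\eta=B(\eta+n'),$$
where $B:N\rightarrow\fm^*$ is an $H$-equivariant homogeneous quadratic map.

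For null $n'$, the second equation has exactly one solution for which $\eta+n'$ is null. To see this, iterate $\eta^{(0)}=0$, $\eta^{(i+1)}=B(\eta^{(i)}+n')$. If $n'$ has positive weights for an integral cocharacter, then $\eta^{(i+1)}-\eta^{(i)}$ has weights greater than $i$, so the sequence becomes constant at such a solution. If $\eta$ is any solution and $\eta+n'$ has positive weights for some integral cocharacter, then $\eta-\eta^{(i)}$ has weights greater than $i$, so $\eta$ is the limit of the sequence. By construction this solution is rational if $n'$ is, and is fixed by every cocharacter of $H$ fixing $n'$.

By \ref{tame}(2) and Lemma \ref{steinberg}, we have $C_{x+n}\subset C_x=\B(H^0)$ for null $n$. A vector $n\in N_{\geq0}$ is null if and only if $n_0$ is null. By (\ref{J}) and the above, the left hand side of the lemma is thus
$$\int_{\B(H^0)}|\fk_{\geq0}|\cdot|N_{>0}|\cdot|\{n'\in E'_0:n'\mbox{ null},\ \mu'(n')=0\}|.$$
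The integrand differs from the one for $\sum J'(n')$ by the factor $|\fm_{\geq0}|\cdot|(\fm^*)_{>0}|=|\fm|$.\hb

\begin{proposition}\label{nullcone} With $\phi$ running over the triples in $\fk_x$, we have
$$\sum_{n\in (E')^{\rm null}}J'(n)=\sum_\phi c'(\phi)\,\st(Z_H(\phi)^0).$$
\end{proposition}

\proof Only $\D'$ occurs in this proof, so we denote it by $(G,K,W,V,0,0)$. We apply Lemma \ref{slopes} to $Y'=0$, $Y''=E$ and $f(n,\xi)=\mu(n)(\xi)$, so that $d=2$. The slope of $(n,\xi)$ is positive if and only if $n$ is null. At a critical point we have $\xi n=0$, and then a positive slope is infinite by \ref{tame}(3). By the second part of the lemma, the slopes between $0$ and $\frac12$ do not contribute. The first part for $\varepsilon=\frac12$ gives, after rescaling $\lambda$ by $2$,
$$\sum_{n\ {\rm null}}J(n)=\int_{\B(G)}\ \sum_{n\in E_{\geq1},\ \xi\in\fk_{\geq-2}}\psi(f(n,\xi)).$$
Here $f$ only depends on the components in $W_1$ and $\fk_{-2}$. For $\xi\in\fk_{-2}$, the form $\omega(\xi\,\cdot\,,\cdot)$ pairs $W_j$ with $W_{2-j}$, so its restriction to $W_1$ has Weil index $\gamma(\xi)$. Let $r_1$ be the rank of $\xi:W_1\rightarrow W_{-1}$. By (\ref{abelian}), we obtain
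$$\sum_{n\ {\rm null}}J(n)=\int_{Y(G)}\frac{|E_{\geq1}|\,|\fk_{>-2}|}{|\fg_{>0}|}\sum_{\xi\in\fk_{-2}}\gamma(\xi)\,q^{-r_1/2}.$$

Put $\fu=\fk^\xi\cap[\xi,\fk]$. Taking homogeneous components in \ref{tame}(5), we see that $\xi\in\fk_{-2}$ extends to exactly $|\fu_0|$ triples $\phi=(e,h,\xi)$ of $\lambda$-weights $(2,0,-2)$. Conversely, fix $\phi$, let $h_\phi$ be the cocharacter given by the diagonal torus of ${\rm SL}_2$, and put $Z=Z_G(\phi)^0$. The $\lambda$ for which $\phi$ has these weights are the $h_\phi+\nu$ with $\nu\in Y(Z)$. Since ${\rm SL}_2$ acts trivially on $\fg/\fk$, we have $|\fg_{>0}|/|\fg^\phi_{>0}|=|\fk_{>0}|/|\fk^\phi_{>0}|$. Applying (\ref{abelian}) to $Z$, we arrive at
$$\sum_{n\ {\rm null}}J(n)=\sum_\phi\gamma(\xi)\int_{\nu\in\B(Z)}q^{\delta(\nu)},$$
where, with weights taken for $h_\phi+\nu$,
$$\delta(\nu)=\dim E_{\geq1}-\tfrac12r_1+\dim\fk_{>-2}-\dim\fk_{>0}+\dim\fk^\phi_{>0}-\dim\fu_0.$$

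Let $\nu\in Y(T)$ for a maximal torus $T$ of $Z$. Over $\overline k$, decompose $V$, $W$ and $\fk$ into irreducible representations ${\rm Sym}^m\otimes\beta$ of ${\rm SL}_2\times T$, and put $b=\langle\beta,\nu\rangle$. Such a summand has the weights $b-m,b-m+2,\ldots,b+m$. As $W$ is self-dual, $\dim W_{\geq1}$ is half the number of weights of $W$ outside the open interval $(-1,1)$. A summand has either one weight in this interval or both weights $\pm1$ precisely if $|b|<m+1$. It has a weight in $(-2,0]$ precisely if $-m-2<b\leq m$. Finally, $\fu$ is spanned by the lowest weight vectors of the summands of $\fk$ with $m>0$. So $\delta(\nu)$ is the sum of the following contributions:
$$\begin{array}{ll}
1-[b<1]&\mbox{for a summand of }V\mbox{ (where }m=0),\\[.5ex]
\frac12\big(m+1-[\,|b|<m+1\,]\big)&\mbox{for a summand of }W,\\[.5ex]
{[-m-2<b<m]}&\mbox{for a summand of }\fk\mbox{ with }m>0,\\[.5ex]
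{[b>-2]}&\mbox{for a summand of }\fk\mbox{ with }m=0.
\end{array}$$
Every inequality in this table is strict and holds at $\nu=0$. Hence $q^{\delta}$ is a linear combination of indicator functions of open convex polyhedra in $Y(T)$ which contain $0$. All of these have the same Euler characteristic as $Y(T)$. We may therefore replace $\delta(\nu)$ by $\delta(0)$ in the integral over $Y(T)$, and by (\ref{abelian}) also in the integral over $\B(Z)$. The table gives $\delta(0)=r(\xi)/2+\dim\fk^\xi$, and $\chi_c(\B(Z))=\st(Z)$.\hb

\begin{theorem}\label{recursion} For every tame datum over a finite field, we have
$$\int_{\B(G),\,\theta\leq0}|E_{>0}|\cdot|\fk_{\geq0}|\cdot|X^\lambda|\ =\ \sum_\phi c(\phi)\,\Sigma(\D^\phi),$$
the sum running over all triples in $\fk$. The zero triple contributes $|\fk|\,\Sigma(\D)$.
\end{theorem}

\proof By (\ref{J}), the left hand side is $\sum_{z\in E}J(z)$. By Lemma \ref{unstable}, we may restrict to semistable $z$. For these and $\lambda\in C_z$, the point $z_0$ lies in the same fibre of $\pi$ as $z$. Hence $J$ vanishes on the fibres whose polystable orbit is not contained in $X$.

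In each remaining fibre, choose a rational polystable point and a slice $N$ as above, and transport it along the orbit. The transported slices at rational points are defined over $k$, since $N$ is $H$-stable. By \ref{tame}(2), the sum becomes $\sum_x\sum_{n\in N^{\rm null}}J(x+n)$, where $x$ runs over all polystable points of $X$. For a triple in $\fk_x$, the decompositions (\ref{decomposition}) and $\fk=\fk_x\oplus\fm$ show that $c(\phi)=|\fm|\,c'(\phi)$. Lemma \ref{slice} and Proposition \ref{nullcone} now give
$$\sum_{z\in E}J(z)=\sum_\phi c(\phi)\sum_{x\in X^\phi\ {\rm polystable}}\st(Z_{G_x}(\phi)^0).$$
The inner sum is $\Sigma(\D^\phi)$ by \ref{tame}(4) and Lemma \ref{steinberg}.\hb

\section{Polynomials counting rational points}\label{counting}

We use \cite[Proposition 6.1]{R}, whose proof does not need the irreducibility assumed there: if a rational function $P\in{\bf Q}(t)$ counts the points of a variety over a finite field and all its finite extensions, then $P\in{\bf Z}[t]$, and $P(1)$ is the Euler characteristic with compact support.

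\begin{theorem}\label{linear} Let $G$ be a split reductive group over ${\bf Z}$ with a representation $V$ and a character $\theta$. There are polynomials $P^s,P^{ss}\in{\bf Z}[t]$ such that $|M^s|=P^s(q)$ and $|M^{ss}|=P^{ss}(q)$ over every finite field. Their values at $1$ are the Euler characteristics of $M^s$ and $M^{ss}$.
\end{theorem}

\proof The formula of Theorem \ref{closed} is a rational function of $q$ which only depends on the root datum, the weights, $\theta$ and $w_0$. This settles $M^s$. Inserting $\sum_{T\supset S}|T|=|Z_G(S)|$ into the last formula of Proposition \ref{moebius} and using (\ref{average}), we get
$$|M^{ss}|=\frac1{|\Wy|}\sum_{w\in\Wy}\ \sum_{S\in\mathcal{L}^w}|M^s(Z_G(S)/S,V^S)|,$$
where $S$ is viewed as a subtorus of $T_w$. Theorem \ref{closed} applies to each summand.\hb

Following Katz \cite{Ka}, a complex variety has polynomial count if there are a model over a finitely generated ring $R\subset{\bf C}$ and a polynomial $P$ such that the model has $P(|k|)$ points for each homomorphism from $R$ to a finite field $k$. By his theorem, $P(uv)$ is then the $E$-polynomial of the variety.

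Our recursions pass through non-split groups, so we have to include twisted forms. Let $\D$ be a complex datum and $\sigma$ an automorphism of $\D$ of finite order, that is, compatible automorphisms of $G$, $W$ and $V$ preserving $K,\omega,\theta,\zeta$. Choose a model over $R$. For $R\rightarrow k$, let $\D_\sigma$ be the datum over $k$ whose Frobenius map is the usual one composed with $\sigma$. We enlarge $R$ tacitly, a finite number of times, so that the subgroups, components and orbit decompositions under discussion spread out over $R$, the tori split, and the data have tame fibres. A number attached to $\D_\sigma$ is called generic if, for such an $R$, it is the value at $q$ of a fixed element of ${\bf Q}(t)$. The order of a $\sigma$-stable connected subgroup is generic, and so is $\st$ of a reductive one.

\begin{lemma}\label{lang} Let $O=Go$ be a $\sigma$-stable conjugacy class of subgroups, of nilpotent elements or of triples. Choose elements $\sigma_1,\ldots,\sigma_l$ of finite order, one in each component of the stabilizer of $o$ in the coset $G\sigma\subset G\rtimes\langle\sigma\rangle$. For every function $F$ invariant under isomorphisms, we have
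$$\frac1{|G_\sigma|}\sum_{o'\in O_\sigma}F(\D_\sigma,o')=\frac1l\sum_{i=1}^l\frac{F(\D_{\sigma_i},o)}{|(G_o^0)_{\sigma_i}|}.$$
\end{lemma}

\proof Every component of a complex linear algebraic group contains an element of finite order. By the Lang--Steinberg theorem, the rational orbits in $O_\sigma$ correspond to the classes of the $l=|G_o/G_o^0|$ components under conjugation by $G_o/G_o^0$, and are represented by the pairs $(\D_{\sigma_i},o)$. The rational stabilizer has order $|(G_o^0)_{\sigma_i}|$ times the order of the centralizer of the $i$-th component in $G_o/G_o^0$. The formula follows.\hb

Classes which are not $\sigma$-stable have no rational members. So a sum over finitely many classes is generic, provided that each summand is generic for all twists fixing the object in question.

\begin{theorem}\label{main} For every complex datum, the varieties $M^s$ and $M^{ss}$ and all Luna strata $M_{(H)}$ have polynomial count. The counting polynomials lie in ${\bf Z}[t]$, and their values at $1$ are the Euler characteristics.
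\end{theorem}

\proof We show that the following numbers are generic for all $\D$ and $\sigma$.

{\it Step 1: Weil indices.} Consider a class of nilpotent elements $\xi$ or of triples $(e,h,\xi)$. If $r(\xi)$ is even, we can assume that the form on $W/\ker\xi$ is hyperbolic over $R$. In the twist by $\sigma_i$, the index $\gamma(\xi)$ is then the determinant of $\sigma_i$ on this space, so it is generic, as is $q^{r(\xi)/2}$. If $r(\xi)$ is odd, replace $\xi$ by $t\xi$ and $e$ by $t^{-1}e$ for a non-square $t\in k$. This permutes the rational members of the class, preserves $\D^\phi$, and changes the sign of $\gamma(\xi)$. Such classes therefore contribute zero to the sums below.

{\it Step 2: the number $|X|$.} By (\ref{gauss}), we have
\begin{equation}\label{fourier}|X|=\frac{|E|}{|\fk|}\sum_{\xi\in\fk}\gamma(\xi)\,q^{-r(\xi)/2}\,\psi(-\zeta(\xi)).\end{equation}
Let $\xi=s+\xi_n$ be the Jordan decomposition, and insert $1=\sum_T|T|/|Z_G(s)^0|$, the sum running over the maximal tori of $Z_G(s)^0$. By Lemma \ref{lang}, we may fix a $\sigma$-stable $T$ and sum over $s\in{\rm Lie}\,T\cap\fk$. Stratify this space according to the roots and weights vanishing at $s$. Only $\sigma$-stable strata have rational points, and $Z_G(s)^0$ and $W^s$ are constant on a stratum.

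The Gauss sum factors along $W=W^s\perp sW$. Let $\dim sW=2n$. The signed discriminant of the form on $sW$ is $(-1)^n\det(s|_{sW})=(\prod\beta(s))^2$, the product running over one weight from each of the $n$ pairs $\pm\beta$. So its Weil index is the sign by which $\sigma$ acts on $\prod\beta$, which is constant on the stratum. The factor from $W^s$ only depends on $\xi_n$, and its sum over the nilpotent $\xi_n\in\fk^s$ is generic by Lemma \ref{lang} and Step 1. Finally $\zeta(\xi_n)=0$, and the sum of $\psi(-\zeta(s))$ over a rational subspace is its cardinality or zero, according to whether $\zeta$ vanishes on it. Moebius inversion over the $\sigma$-stable strata shows that the sum over a stratum is generic.

{\it Step 3: the numbers $\Sigma(\D)$ and $a(S)$.} Rewrite the left hand side of Theorem \ref{recursion} by (\ref{abelian}), and apply Lemma \ref{lang} to the maximal tori. For a $\sigma$-stable torus, the integral is a finite sum over cones in the fixed space of $\sigma$, whose terms are generic by Step 2 for the data $\D^\lambda$. On the right hand side, $\dim Z_G(\phi)<\dim G$ for $\phi\neq0$. By induction on $\dim G$, Lemma \ref{lang} and Step 1, the sum over these $\phi$ is generic. Hence $\Sigma(\D)$ is generic.

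If $S$ is a $\sigma$-stable flat, the flats $S'\supset S$ form finitely many $Z_G(S)$-classes, and $m(S,S')$ only depends on the action of the twist on $S'$. So $a(S)$ is generic by Proposition \ref{moebius} and Lemma \ref{lang}.

{\it Step 4: the strata.} Let $X_H\neq\emptyset$ be the set of polystable points of $X$ with stabilizer exactly $H$. We show by descending induction on $H$ that $|X_H|$ is generic whenever $\sigma$ normalizes $H$. Put $C=Z_G(H)^0$ and $S=Z(H)^0$. By Luna's criterion, the number $a(S)$ for the datum $\D^H$ counts the polystable $x\in X^H$ with $(G_x\cap C)^0=S$. It thus equals
$$|X_H|+\sum_{H'\supsetneq H,\ (H'\cap C)^0=S}|X_{H'}|.$$
The stabilizers $H'$ occurring here form finitely many $C$-classes, since $(G/H')^H$ is a finite union of $C$-orbits \cite{Ri}. So their sum is generic by induction and Lemma \ref{lang}, applied to the action of $C$. By Step 3, $|X_H|$ is generic.

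Finally, (\ref{orbit}) gives $|M_{(H)}|=\sum_{H'}|(H')^0|\,|X_{H'}|/|G|$, summed over the conjugates $H'$ of $H$. This is generic by Lemma \ref{lang}. As $M^s$ and $M^{ss}$ are unions of strata, the theorem follows from the case $\sigma=1$.\hb

For cotangent representations, the ground ring need not be extended.

\begin{proposition}\label{cotangent} Let $\D$ be defined over ${\bf Z}[\frac12]$, with $G$ split, $\zeta=0$ and $W=U\oplus U^*$ with its standard form. Then the counting polynomials of $M^s$ and $M^{ss}$ are valid over all finite fields of sufficiently large characteristic.
\end{proposition}

\proof All data met in Steps 2 and 3 again have $W=U\oplus U^*$ over $k$, so all Weil indices are $1$. Define the type of such a datum to consist of the root data of $G$ and $K$, the weights of $U$ and $V$, the character $\theta$ and the coset $\Wy w_0$. It suffices to replace Lemma \ref{lang} in these steps by formulas which only involve types and $q$. For sums over maximal tori and flats, this is done by (\ref{average}), as in the proof of Theorem \ref{linear}. Sums over nilpotent elements $\xi$ reduce to sums over triples, since $\xi$ lies in $|\fk^\xi\cap[\xi,\fk]|$ of them.

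In a sum $\sum_\phi F(\phi)$, insert $1=\sum_S|S|/|Z|$ over the maximal tori $S$ of $Z=Z_G(\phi)^0$. Then $S$ is the connected centre of $L=Z_G(S)$, and $\phi$ is distinguished in $L$. The geometric classes of distinguished triples are given by a list of weighted Dynkin diagrams which is the same in all large characteristics \cite[Chapter 5]{Ca}. A class with Frobenius stable diagram is a quotient of $L/S$ by a finite group, so it has $|L|/|S|$ points. The diagram determines $c(\phi)$. It also determines the type of $\D^\phi$, because the character of $S$ on the $\phi$-invariants of a representation is the difference of its characters in $h_\phi$-weights $0$ and $2$. With (\ref{tori}) and (\ref{average}) we obtain
$$\frac1{|G|}\sum_\phi F(\phi)=\frac1{|\Wy|}\sum_{w\in\Wy w_0}\ \sum_{(L,\Delta)}\frac{F}{|Z|},$$
where $L\supset T_w$ is a $w$-stable Levi subgroup whose roots belong to $K$, and $\Delta$ is a $w$-stable distinguished diagram of $L$. This has the required form.\hb

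\section{Examples and comments}\label{examples}

Let $G={\rm PGL}_2$ act on $m$-tuples of $2\times2$-matrices, with $\theta=0$. The flats are $1$ and $T$, and Theorem \ref{closed} reads
$$|M^s|=\frac12\left(\frac{q^{4m-1}-2q^{3m-1}+q^{2m}}{q-1}-\frac{q^{4m-1}+q^{2m}}{q+1}\right)=q^{2m}\frac{(q^m-1)(q^{m-1}-1)}{q^2-1},$$
in agreement with \cite{R}.

Taking $G={\rm SL}_n\times{\bf G}_m$, Theorem \ref{linear} applies to the moduli of stable hypersurfaces of any degree and dimension, in all characteristics. For binary forms of degree $2n$, the formula gives
$$|M^s|=q\,\frac{(q^n-1)(q^{n-1}-1)}{(q-1)(q^2-1)}.$$

\example Let $G=K={\rm SL}_2$ and $W=k^2\otimes Q$, where $Q$ is a non-degenerate quadratic space of dimension $2n\geq4$, and let $V$, $\theta$, $\zeta$ be zero. Put $\kappa=1$ if $Q$ is hyperbolic and $\kappa=-1$ otherwise. By (\ref{fourier}),
$$q^3|X|=q^{4n}+\kappa(q^2-1)q^{3n}+(q^3-q^2)q^{2n}.$$
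The building consists of $q+1$ rays, there are $q^3-q$ non-zero triples, and $0$ is the only polystable point which is not stable. So Theorem \ref{recursion} reads
$$q^3|X|-(q+1)q^{2n+2}=q^3(|X^s|-q)+(q^3-q)\kappa q^{n+1},$$
and we find
$$|M^s|=\frac{(q^{2n-2}-1)(q^n-\kappa)(q^{n-2}+\kappa)}{q^2-1}.$$
This is $q-1$ times the number of isotropic planes in $Q$, as it should be.

If $Q$ is defined over ${\bf Q}$ and its signed discriminant is not a square, the sign $\kappa$ depends on $q$. So the ground ring of a given model may indeed have to be extended in Theorem \ref{main}. Small primes have to be excluded as well. Let $G=K={\bf G}_m$ act on a symplectic plane with weights $\pm p$, for an odd prime $p$, and let $V$, $\theta$, $\zeta$ be zero. Then $M^s$ has $q-1$ points in characteristic $p$, where $\mu$ vanishes, and is empty in the other characteristics.

Our method does not decide whether a Hamiltonian reduction is counted by some other polynomial in each of the excluded characteristics.

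\begin{thebibliography}{99}
\bibitem{BMRT} M. Bate, B. Martin, G. R\"ohrle, R. Tange, Closed orbits and uniform $S$-instability in geometric invariant theory, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{BSV} T. Bozec, O. Schiffmann, E. Vasserot, On the number of points of nilpotent quiver varieties over finite fields, arXiv:1701.01797.
\bibitem{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo, T. P\u adurariu, Cohomology of symmetric stacks, preprint, 2025.
\bibitem{BHIK} C. Bu, D. Halpern-Leistner, A. Ib\'a\~nez N\'u\~nez, T. Kinjo, Intrinsic Donaldson--Thomas theory I. Component lattices of stacks, preprint, 2025.
\bibitem{Ca} R. W. Carter, Finite groups of Lie type, Wiley, 1985.
\bibitem{CB} W. Crawley-Boevey, Normality of Marsden--Weinstein reductions for representations of quivers, Math. Ann. 325 (2003).
\bibitem{CBVdB} W. Crawley-Boevey, M. Van den Bergh, Absolutely indecomposable representations and Kac--Moody Lie algebras, Invent. Math. 155 (2004).
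\bibitem{HL} D. Halpern-Leistner, On the structure of instability in moduli theory, arXiv:1411.0627.
\bibitem{Ha} T. Hausel, Betti numbers of holomorphic symplectic quotients via arithmetic Fourier transform, Proc. Natl. Acad. Sci. USA 103 (2006).
\bibitem{Jo} D. Joyce, Motivic invariants of Artin stacks and `stack functions', Q. J. Math. 58 (2007).
\bibitem{Ka} N. M. Katz, appendix to T. Hausel, F. Rodriguez-Villegas, Mixed Hodge polynomials of character varieties, Invent. Math. 174 (2008).
\bibitem{Ke} G. R. Kempf, Instability in invariant theory, Ann. of Math. 108 (1978).
\bibitem{Ki} A. D. King, Moduli of representations of finite-dimensional algebras, Quart. J. Math. Oxford 45 (1994).
\bibitem{Kir} F. C. Kirwan, Cohomology of quotients in symplectic and algebraic geometry, Princeton University Press, 1984.
\bibitem{Ko} B. Kostant, The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group, Amer. J. Math. 81 (1959).
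\bibitem{L1} D. Luna, Slices \'etales, M\'em. Soc. Math. France 33 (1973).
\bibitem{L2} D. Luna, Adh\'erences d'orbite et invariants, Invent. Math. 29 (1975).
\bibitem{MR} S. Mozgovoy, M. Reineke, On the number of stable quiver representations over finite fields, arXiv:0708.1259.
\bibitem{R} M. Reineke, Counting rational points of quiver moduli, Int. Math. Res. Not. (2006), Article ID 70456; arXiv:math/0505389.
\bibitem{Ri} R. W. Richardson, On orbits of algebraic groups and Lie groups, Bull. Austral. Math. Soc. 25 (1982).
\bibitem{Se} J.-P. Serre, Compl\`ete r\'eductibilit\'e, S\'eminaire Bourbaki, Exp. 932, Ast\'erisque 299 (2005).
\end{thebibliography}

\end{document}
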